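\documentclass[leqno]{amsproc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{subsubsection}{section}
\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lemm}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\COp}{\mathsf{C}}
\newcommand{\DOp}{\mathsf{D}}
\newcommand{\EOp}{\mathsf{E}}
\newcommand{\GOp}{\mathsf{G}}
\newcommand{\OOp}{\mathsf{O}}
\newcommand{\POp}{\mathsf{P}}
\newcommand{\QOp}{\mathsf{Q}}
\newcommand{\SOp}{\mathsf{S}}
\newcommand{\WOp}{\mathsf{W}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\val}{val}

\title[Little discs operads over the $p$-adic integers]{Rescaled formality and wrong-way morphisms for the little discs operads over the $p$-adic integers}
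\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, at every odd prime $p$, which morphisms between the homology operads of the little discs operads
are realized by morphisms of chain operads over $\ZZ_p$.
In particular, the formality theorem of Kontsevich and Tamarkin holds over $\ZZ_p$, in all arities at once,
after the product is multiplied by $p$, and the bracket needs no rescaling.
We then lift our morphisms to the $p$-complete sphere spectrum.
We obtain a morphism from the non-unitary $E_\infty$-operad to the $E_2$-operad which multiplies the product by $p^3$.
At the prime $2$ we prove the same existence statements with larger constants.
The proofs combine the action of the Grothendieck--Teichm\"uller group with a gauge construction,
the Koszul duality of $E_n$-operads, and the Adams vanishing line.
\end{abstract}

\maketitle

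\section*{Introduction}

This article measures the failure of the formality of the little discs operads over the $p$-adic integers,
and decides which morphisms exist between these operads once we pass from spaces to chains.

The little $n$-discs operad is formal in characteristic zero,
by theorems of Tamarkin~\cite{Tamarkin} for $n=2$ and of Kontsevich~\cite{Kontsevich} in general (see also~\cite{LambrechtsVolic}).
Every morphism between the homology operads is therefore realized by a morphism of chain operads over such a field.
Formality fails in characteristic $p$, already because the symmetric groups act freely on configuration spaces.
Salvatore~\cite{SalvatorePlanar} showed that, for $n=p=2$, it fails even when these actions are forgotten.
The known positive results are of two kinds.
The bracket alone can be realized over $\ZZ$ in all arities, by work of Fresse~\cite{FresseKoszul}.
The whole homology operad can be realized modulo $p$ in a range of degrees which depends on $p$,
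by work of Cirici--Horel~\cite{CiriciHorel} and Boavida de Brito--Horel~\cite{BoavidaHorel}
(see~\cite{CiriciHorelAdic} for recent results on configuration spaces).
These results leave open whether the product and the bracket can be realized together over $\ZZ_p$,
with non-zero coefficients and with no bound on the arity or on the degree.

In spaces the situation is rigid.
The Borsuk--Ulam theorem excludes any morphism from the little $m$-discs operad to the little $n$-discs operad for $m>n$,
and Horel--Krannich--Kupers~\cite{HKK} proved that every endomorphism is an equivalence.
We will see that both statements fail for non-unitary operads in chain complexes, and also in spectra.

\medskip
We write $\EOp_n$ for the chain operad of little $n$-discs with coefficients in $\ZZ_p$, with no operation in arity zero,
and $\GOp_n$ for its homology.
For $2\leq n<\infty$, the operad $\GOp_n$ is generated by a product $\mu$ of degree $0$ and a bracket $\lambda$ of degree $n-1$.
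All morphisms are taken in the homotopy category of operads.
A morphism between two of the operads $\EOp_n$, $\GOp_n$ has \emph{type} $(v,w)$
if it induces $\mu\mapsto v\mu$ and $\lambda\mapsto w\lambda$ in homology.
A morphism $\EOp_m\rightarrow\EOp_n$ with $m\neq n$ carries the bracket to zero, and it has \emph{degree} $v$ if it induces $\mu\mapsto v\mu$.
The type, or the degree, determines the induced morphism in homology.

We prove:

\begin{thmA}
Let $p$ be an odd prime, let $2\leq n<\infty$, and let $v,w\in\ZZ_p$.
\begin{enumerate}
\item A morphism $\GOp_n\rightarrow\EOp_n$ of type $(v,w)$ exists if and only if $p$ divides $v$.
\item A morphism $\EOp_n\rightarrow\GOp_n$ of type $(v,w)$ exists if and only if $p$ divides $w$.
\item A morphism $\EOp_n\rightarrow\EOp_n$ of type $(v,w)$ exists if and only if $v$ and $w$ are both units or both divisible by $p$.
\item For $n<m\leq\infty$, a morphism $\EOp_m\rightarrow\EOp_n$ of degree $v$ exists if and only if $p$ divides $v$.
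\end{enumerate}
For $p=2$, these conditions are still necessary, and they are sufficient when divisibility by $2$ is replaced by divisibility by $8$.
\end{thmA}

For $2\leq m<n$, a multiple of the standard inclusion realizes any given degree.
Theorem~A thus solves the realization problem completely at odd primes.
The morphism of type $(p,1)$ in assertion~(1) becomes a formality quasi-isomorphism when $p$ is inverted.

Our second result concerns the operads $\SOp_n$ obtained by smashing the little $n$-discs operad with the $p$-complete sphere spectrum.
We define types and degrees through homology with coefficients in $\ZZ_p$.
We set $a=1$ for $p$ odd and $a=3$ for $p=2$.

\begin{thmB}
Let $p$ be any prime and let $2\leq n<\infty$.
\begin{enumerate}
\item For $n<m\leq\infty$, there is a morphism $\SOp_m\rightarrow\SOp_n$ of degree $v$ for every $v\in p^{a+2}\ZZ_p$.
The degree of any such morphism is divisible by $p$.
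\item There is an endomorphism of $\SOp_n$ of type $(v,w)$ for all $v,w\in p^{a+\lceil 3n/2\rceil}\ZZ_p$.
\end{enumerate}
\end{thmB}

The constant in assertion~(1) depends neither on $m$ nor on $n$.
It follows that a non-unital $E_2$-algebra in $p$-complete spectra carries a natural $E_\infty$-structure
once its product is multiplied by $p^{a+2}$.
We do not know the optimal constants in Theorem~B, nor in Theorem~A for $p=2$.

\medskip
The proof starts from an automorphism which acts on homology by the powers of a unit $\chi$.
Deducing formality from such an automorphism is an idea of Deligne and Sullivan.
It was adapted to operads in~\cite{GNPR}, applied to the little discs by Petersen~\cite{Petersen},
and used with torsion coefficients in~\cite{CiriciHorel,BoavidaHorel}.
Over $\ZZ_p$, the homotopy eigenspaces of this automorphism have torsion homology, of order controlled by the numbers $\chi^i-1$.
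The same numbers govern the bounds of Alekseev--Podkopaeva--\v{S}evera~\cite{APS} for the denominators of associators.
We remove all this torsion in one step by a gauge in the sense of Berthelot--Ogus~\cite[\S 8]{BerthelotOgus}
(compare the functor $L\eta$ of~\cite[\S 6]{BMS}).
The main observation is that the gauges can be chosen, arity by arity, so as to define a suboperad.
To pass from chains to spectra, we use Burklund's idea~\cite{Burklund}
of moving obstructions above the Adams vanishing line by means of a power of $p$.

In~\S\ref{Gauges}, we construct the morphism $\GOp_n\rightarrow\EOp_n$.
In~\S\ref{Duality}, we dualize it, we establish the necessary conditions, and we complete the proof of Theorem~A.
We prove Theorem~B in~\S\ref{Sphere}, and we record two consequences for algebras in~\S\ref{Applications}.
Our conventions are collected in a preliminary section.

\section*{Background and conventions}

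\subsubsection{Operads in dg-modules}\label{Background:DG}
A dg-module is a $\ZZ$-graded complex of $\ZZ_p$-modules whose differential $\partial$ has degree $-1$.
We write $\val$ for the $p$-adic valuation, and $N[c]$ for the submodule of a module $N$ annihilated by $c$.
Our operads in dg-modules are connected: $\POp(0)=0$ and $\POp(1)=\ZZ_p$.
They form a model category in which the weak equivalences are the quasi-isomorphisms and the fibrations are the surjections
(see~\cite{Hinich,BergerMoerdijk,FresseCobar}).
The components of a cofibrant operad are cofibrant dg-modules, and hence are torsion-free.
The word \emph{morphism} refers to the homotopy category. We say \emph{strict morphism} for an actual map of operads.

\subsubsection{The little discs operads}\label{Background:Discs}
For finite $n$, we let $\DOp_n$ be the Fulton--MacPherson model of the little $n$-discs operad, with $\DOp_n(0)=\emptyset$ and $\DOp_n(1)$ a point
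(see~\cite{GetzlerJones,SalvatoreLabels}).
For $r\geq 2$, the space $\DOp_n(r)$ is a compact manifold with corners of dimension $n(r-1)-1$, on which $\Sigma_r$ acts freely.
It is equivalent to the space of configurations of $r$ points in $\RR^n$.
We let $\DOp_\infty$ be the operad with one point in each positive arity.
We set $\EOp_n=C_*(\DOp_n;\ZZ_p)$, so that $\EOp_\infty$ is the commutative operad $\COp$.

Let $2\leq n<\infty$.
By Cohen's computation~\cite{Cohen}, the module $\GOp_n(r)=H_*(\EOp_n(r))$ is free of finite rank.
It is concentrated in the degrees $(n-1)j$ with $0\leq j\leq r-1$.
The component of degree $(n-1)j$ is spanned by composites of $j$ brackets and $r-1-j$ products.
A morphism of type $(v,w)$ therefore acts on this component by $v^{r-1-j}w^j$.

\subsubsection{Elementary morphisms}\label{Background:Elementary}
Both exponents $r-1-j$ and $j$ are additive under operadic composition.
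Hence $\GOp_n$ has a strict endomorphism of any type $(v,w)$.
For the same reason, multiplication by $v^{r-1}$ in arity $r$ is a strict endomorphism of any operad, and it has type $(v,v)$ on $\EOp_n$.
We also use the inclusion $\COp\rightarrow\GOp_n$ and the standard morphisms $\EOp_n\rightarrow\EOp_m$ for $n<m\leq\infty$.
These preserve $\mu$.

\subsubsection{Operads in spectra}\label{Background:Spectra}
For spectra we work with $\infty$-categories, and group actions are understood in the Borel sense.
We write $\Sph_p$ for the $p$-complete sphere, and we set $\SOp_n=\Sph_p\wedge(\DOp_n)_+$, an operad in $\Sph_p$-modules.
We identify the derived $\infty$-category of $\ZZ_p$ with the symmetric monoidal $\infty$-category of $H\ZZ_p$-modules.
An operad in dg-modules then gives an operad in $H\ZZ_p$-modules, a quasi-isomorphism gives an equivalence,
and $\EOp_n$ gives $H\ZZ_p\wedge(\DOp_n)_+$.

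\section{Gauges and the rescaled formality morphism}\label{Gauges}

In this section we construct a morphism $\GOp_n\rightarrow\EOp_n$ of type $(p^a,1)$.
We fix $2\leq n<\infty$ and we put $\nu=n-1$.
Our input is the following known result.

\begin{thm}[{see~\cite{Drinfeld,Horel} for $n=2$ and~\cite{BoavidaHorel} in general}]\label{Gauges:Automorphisms}
For every unit $\chi\in\ZZ_p^{\times}$, the operad $\EOp_n$ has an automorphism of type $(1,\chi)$.
\end{thm}

\begin{proof}[Comments]
We recall the construction for $n=2$.
The operad $\DOp_2$ is equivalent to the nerve of the operad of parenthesized braids (see~\cite{Tamarkin,FresseBook}).
The profinite Grothendieck--Teichm\"uller group acts on the profinite completion of this operad in groupoids.
It acts on the completed pure braid group on two strands through the cyclotomic character, which is onto $\widehat{\ZZ}^{\times}$.
The continuous $\ZZ_p$-chains on the nerve of the completed operad form an operad in dg-modules which inherits the action.
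This operad is quasi-isomorphic to $\EOp_2$ because pure braid groups are good in the sense of Serre.
The action for general $n$ is constructed by Boavida de Brito and Horel.
\end{proof}

The existence statements of Theorem~A(4) and of Theorem~B(1) use only the case $n=2$ of this theorem.

\subsubsection{The denominators}\label{Gauges:Denominators}
For $p$ odd, we let $\chi$ be a topological generator of $\ZZ_p^{\times}$. For $p=2$, we take $\chi=3$.
For $k\geq 0$ we set
\begin{equation*}
\delta(k)=\val\bigl((\chi-1)(\chi^2-1)\cdots(\chi^k-1)\bigr).
\end{equation*}
This is a non-decreasing function with $\delta(0)=0$.

\begin{lemm}\label{Gauges:Estimate}
We have $\delta(k)+\delta(l)\leq\delta(k+l)$ and $\delta(k)\leq ak$ for all $k,l\geq 0$.
\end{lemm}

\begin{proof}
The difference $\delta(k+l)-\delta(k)-\delta(l)$ is the valuation of a Gaussian binomial coefficient evaluated at $\chi$.
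This coefficient is a polynomial with integer coefficients, which gives the first inequality.

For $p$ odd, $\val(\chi^i-1)$ is $1+\val(i)$ if $p-1$ divides $i$, and is zero otherwise.
With $t=\lfloor k/(p-1)\rfloor$, we get
\begin{equation*}
\delta(k)=t+\val(t!)\leq\frac{tp}{p-1}\leq\frac{kp}{(p-1)^2}\leq k.
\end{equation*}
For $p=2$, $\val(3^i-1)$ is $1$ for $i$ odd and $2+\val(i)$ for $i$ even.
With $t=\lfloor k/2\rfloor$, we get $\delta(k)=k+2t+\val(t!)\leq k+3t\leq 3k$.
\end{proof}

\subsubsection{Gauges}\label{Gauges:Definition}
Let $M$ be a torsion-free dg-module concentrated in degrees $d\geq d_0$.
Let $e$ be a non-increasing function from these degrees to the non-negative integers.
We define a dg-submodule $M^e\subset M$ by
\begin{equation*}
M^e_d=\{\,x\in p^{e(d)}M_d\ :\ \partial x\in p^{e(d-1)}M_{d-1}\,\},
\end{equation*}
where the condition on $\partial x$ is empty for $d=d_0$.

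\begin{lemm}\label{Gauges:Homology}
Multiplication by $p^{e(d)}$ on cycles induces an isomorphism
\begin{equation*}
H_d(M)/H_d(M)[p^{e(d)-e(d+1)}]\xrightarrow{\simeq}H_d(M^e).
\end{equation*}
\end{lemm}

\begin{proof}
As $M$ is torsion-free, the cycles of $M^e_d$ are the elements $p^{e(d)}z$ with $z$ a cycle of $M_d$.
Such an element bounds in $M^e$ if and only if $p^{e(d)}z=p^{e(d+1)}\partial y$ for some $y\in M_{d+1}$.
This says that $p^{e(d)-e(d+1)}z$ bounds in $M$.
\end{proof}

\subsubsection{Homotopy eigenspaces}\label{Gauges:Eigenspaces}
Let $\OOp$ be a cofibrant model of $\EOp_n$.
Every operad is fibrant, so the automorphism of Theorem~\ref{Gauges:Automorphisms} is represented by a strict morphism $\psi:\OOp\rightarrow\OOp$.
It acts by $\chi^i$ on $H_{\nu i}(\OOp(r))$.

We factor the diagonal of $\OOp$ as an acyclic cofibration $\OOp\rightarrow\OOp^I$ followed by a fibration $(d_0,d_1):\OOp^I\rightarrow\OOp\times\OOp$.
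The operad $\OOp^I$ is cofibrant, hence torsion-free.
The strict morphisms $d_0$ and $d_1$ induce the same isomorphism in homology.
For $j\geq 0$, we set
\begin{equation*}
A_j(r)=\ker\bigl(d_0-\chi^{-j}\psi d_1:\OOp^I(r)\rightarrow\OOp(r)\bigr).
\end{equation*}
We let $M_j(r)\subset A_j(r)$ consist of the cycles of degree $\nu j$ and of all elements of degree greater than $\nu j$.
In arity one we have $M_0(1)=\ZZ_p$, and $M_j(1)=0$ for $j>0$.

The modules $M_j(r)$ are stable under $\Sigma_r$.
Since $d_0$, $d_1$ and $\psi$ are strict morphisms of operads, the partial composites of $\OOp^I$ restrict to maps
\begin{equation}\label{GradedComposition}
\circ_i:M_j(r)\otimes M_k(s)\rightarrow M_{j+k}(r+s-1).
\end{equation}

\begin{lemm}\label{Gauges:EigenspaceHomology}
Let $r\geq 2$. The map $d_1$ induces a surjection $H_{\nu j}(M_j(r))\rightarrow H_{\nu j}(\OOp(r))$.
Let $T_{\nu j}$ be its kernel, and put $T_d=H_d(M_j(r))$ for $d>\nu j$.
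Then $T_d=0$ unless $d=\nu i-1$ for some $i$ with $j<i\leq r-1$.
In that case $T_d$ is annihilated by $\chi^{i-j}-1$.
\end{lemm}

\begin{proof}
The map which defines $A_j(r)$ is surjective because $(d_0,d_1)$ is.
We obtain an exact sequence
\begin{equation*}
H_{d+1}(\OOp(r))\xrightarrow{\theta}H_{d+1}(\OOp(r))\rightarrow H_d(A_j(r))\xrightarrow{d_1}H_d(\OOp(r))\xrightarrow{\theta}H_d(\OOp(r)),
\end{equation*}
where $\theta$ is multiplication by $1-\chi^{i-j}$ in degree $\nu i$.
The homology of $\OOp(r)$ is torsion-free and $\chi$ has infinite order.
So $\theta$ vanishes in degree $\nu j$ and is injective in all other degrees.
For $d\geq\nu j$, we have $H_d(M_j(r))=H_d(A_j(r))$, and $T_d$ is the cokernel of $\theta$ in degree $d+1$.
The lemma now follows from the description of $\GOp_n(r)$ in~\S\ref{Background:Discs}.
\end{proof}

\subsubsection{The gauged operad}\label{Gauges:Operad}
For $r\geq 1$, $j\geq 0$ and $d\geq\nu j$, we put
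\begin{equation*}
e_{r,j}(d)=\max\bigl(0,\ a(r-1-j)-\delta(\lfloor d/\nu\rfloor-j)\bigr).
\end{equation*}
This function is non-increasing in $d$. We set
\begin{equation*}
Q_j(r)=M_j(r)^{e_{r,j}}\qquad\text{and}\qquad\QOp(r)=\bigoplus_{j\geq 0}Q_j(r).
\end{equation*}

\begin{lemm}\label{Gauges:Closure}
The maps~\eqref{GradedComposition} make $\QOp$ a connected operad, and $d_1$ defines a strict morphism $\QOp\rightarrow\OOp$.
\end{lemm}

\begin{proof}
The function $\delta$ is non-decreasing and superadditive. Hence
\begin{equation*}
\delta(\lfloor d/\nu\rfloor-j)+\delta(\lfloor d'/\nu\rfloor-k)\leq\delta(\lfloor(d+d')/\nu\rfloor-j-k).
\end{equation*}
The quantity $r-1-j$ is additive under composition. We deduce that
\begin{equation}\label{GaugeInequality}
e_{r,j}(d)+e_{s,k}(d')\geq e_{r+s-1,j+k}(d+d').
\end{equation}
Let $x\in Q_j(r)$ and $y\in Q_k(s)$ have degrees $d$ and $d'$.
By~\eqref{GaugeInequality}, the composite $x\circ_i y$ is divisible in $M_{j+k}(r+s-1)$ by the required power of $p$.
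The same inequality, in the degrees $(d-1,d')$ and $(d,d'-1)$, gives the required divisibility of each non-zero term of
\begin{equation*}
\partial(x\circ_i y)=\partial x\circ_i y\pm x\circ_i\partial y.
\end{equation*}
Thus $x\circ_i y\in Q_{j+k}(r+s-1)$.
We have $\QOp(1)=\ZZ_p$, and the operad axioms are inherited from $\OOp^I$.
\end{proof}

\begin{lemm}\label{Gauges:Purity}
The homology of $Q_j(r)$ is concentrated in degree $\nu j$, and it vanishes for $j>r-1$.
For $j\leq r-1$, the map $d_1$ identifies it with $p^{a(r-1-j)}H_{\nu j}(\OOp(r))$.
\end{lemm}

\begin{proof}
The case $r=1$ is clear, so let $r\geq 2$.
For $j>r-1$, the dg-module $M_j(r)$ is acyclic by Lemma~\ref{Gauges:EigenspaceHomology}, and so is $Q_j(r)$ by Lemma~\ref{Gauges:Homology}.

Suppose that $j\leq r-1$.
For $j\leq i\leq r-1$, Lemma~\ref{Gauges:Estimate} gives $\delta(i-j)\leq a(r-1-j)$.
So the maximum in the definition of $e_{r,j}(d)$ is attained by its second term for all $d\leq\nu(r-1)$.
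For $j<i\leq r-1$, we obtain
\begin{equation*}
e_{r,j}(\nu i-1)-e_{r,j}(\nu i)=\delta(i-j)-\delta(i-j-1)=\val(\chi^{i-j}-1).
\end{equation*}
By Lemma~\ref{Gauges:EigenspaceHomology}, every module $T_d$ is therefore annihilated by $p^{e_{r,j}(d)-e_{r,j}(d+1)}$.
Lemma~\ref{Gauges:Homology} shows that $H_d(Q_j(r))=0$ for $d>\nu j$.
Since $H_{\nu j}(\OOp(r))$ is torsion-free, it also gives
\begin{equation*}
H_{\nu j}(Q_j(r))\simeq H_{\nu j}(M_j(r))/T_{\nu j}\simeq H_{\nu j}(\OOp(r)).
\end{equation*}
Under this isomorphism, $d_1$ is multiplication by $p^{e_{r,j}(\nu j)}=p^{a(r-1-j)}$.
\end{proof}

We can now conclude:

\begin{thm}\label{Gauges:Formality}
There is a morphism $\GOp_n\rightarrow\EOp_n$ of type $(p^a,1)$.
\end{thm}

\begin{proof}
The dg-module $Q_j(r)$ vanishes below degree $\nu j$.
Consider the map $\pi:\QOp\rightarrow H_*(\QOp)$ which sends an element of $Q_j(r)$ to its homology class if it has degree $\nu j$,
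and to zero otherwise.
It is a quasi-isomorphism by Lemma~\ref{Gauges:Purity}.
It preserves composites: a composite of elements of $Q_j$ and $Q_k$ has degree $\nu(j+k)$ only when the factors have degrees $\nu j$ and $\nu k$.

By Lemma~\ref{Gauges:Purity} again, $d_1$ identifies $H_*(\QOp)$ with the image of the endomorphism of $\GOp_n$ of type $(p^a,1)$.
This endomorphism is injective, so it gives an isomorphism $\GOp_n\simeq H_*(\QOp)$. The zigzag
\begin{equation*}
\GOp_n\simeq H_*(\QOp)\xleftarrow[\sim]{\ \pi\ }\QOp\xrightarrow{\ d_1\ }\OOp
\end{equation*}
is the required morphism.
\end{proof}

\section{Koszul duality and the necessary conditions}\label{Duality}

We use Koszul duality to reverse the morphism of Theorem~\ref{Gauges:Formality}.
We then show that a single argument, in arity $p$, accounts for all the divisibility conditions of Theorem~A.

\subsubsection{The duality functor}\label{Duality:Functor}
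For an operad $\POp$, we let $K(\POp)$ be the linear dual of the operadic bar construction of a cofibrant replacement of $\POp$.
This defines a contravariant functor on the homotopy category of operads.
In arity two, $K(\POp)(2)$ is the derived dual of $\POp(2)$, shifted down by one degree.
We write $\Lambda$ for the operadic suspension, which shifts the component of arity $r$ down by $r-1$ degrees.
We need the following theorem, which holds over $\ZZ$ and hence over $\ZZ_p$.

\begin{thm}[{see~\cite{FresseKoszul}, and~\cite{GetzlerJones} for the origin of the second assertion}]\label{Duality:SelfDuality}
For $2\leq n<\infty$, there are weak equivalences $K(\EOp_n)\simeq\Lambda^n\EOp_n$ and $K(\GOp_n)\simeq\Lambda^n\GOp_n$.\qed
\end{thm}

The classes dual to $\mu$ and $\lambda$ lie in degrees $-1$ and $-n$ of $K(\POp)(2)$, for $\POp=\EOp_n$ or $\GOp_n$.
The classes $\mu$ and $\lambda$ lie in degrees $-n$ and $-1$ of $\Lambda^n\POp(2)$.
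These equivalences therefore exchange the product and the bracket, up to units.
Applying the functor $\Lambda^{-n}K$, we get:

\begin{prop}\label{Duality:Exchange}
A morphism of type $(v,w)$ between two of the operads $\EOp_n$ and $\GOp_n$ gives rise to a morphism in the opposite direction,
of type $(uw,u'v)$ for some units $u$ and $u'$.\qed
\end{prop}

The next lemma is a form of the Borsuk--Ulam theorem.

\begin{lemm}\label{Duality:BorsukUlam}
Let $f$ be an endomorphism of type $(v,w)$ of $\EOp_n$, regarded as an operad either in dg-modules or in $H\ZZ_p$-modules.
If $p$ divides $w$, then $p$ divides $v$.
\end{lemm}

\begin{proof}
Let $C_p\subset\Sigma_p$ be a cyclic subgroup of order $p$.
In arity $p$, the morphism $f$ gives an endomorphism of $C_*(\DOp_n(p);\FF_p)$ in the derived category of $\FF_p[C_p]$-modules.
It therefore acts on the spectral sequence
\begin{equation*}
E_2^{s,t}=H^s(C_p;H^t(\DOp_n(p);\FF_p))\Rightarrow H^{s+t}(\DOp_n(p)/C_p;\FF_p).
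\end{equation*}
On the row $t=(n-1)j$, it acts by $v^{p-1-j}w^j$.
Suppose that $p$ divides $w$ but not $v$.
Then $f$ acts by zero on the rows $t>0$, and invertibly on the row $t=0$.
So every differential with values in the row $t=0$ vanishes, and $H^*(C_p;\FF_p)$ injects into $H^*(\DOp_n(p)/C_p;\FF_p)$.
This is impossible, since $\DOp_n(p)/C_p$ is finite dimensional.
\end{proof}

\begin{proof}[Proof of Theorem~A]
We first construct the morphisms, at any prime.

Theorem~\ref{Gauges:Formality} and the endomorphisms of $\GOp_n$ give morphisms $\GOp_n\rightarrow\EOp_n$ of all types $(v,w)$ with $v\in p^a\ZZ_p$.
Proposition~\ref{Duality:Exchange} and the endomorphisms of $\GOp_n$ then give morphisms $\EOp_n\rightarrow\GOp_n$ of all types $(v,w)$ with $w\in p^a\ZZ_p$.
If $v,w\in p^a\ZZ_p$, the composite of a morphism $\EOp_n\rightarrow\GOp_n$ of type $(1,w)$ with a morphism $\GOp_n\rightarrow\EOp_n$ of type $(v,1)$
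has type $(v,w)$.
If $v$ and $w$ are units, we compose the endomorphism of type $(v,v)$ of~\S\ref{Background:Elementary} with an automorphism of type $(1,w/v)$.
Finally, for $m>n$ and $v\in p^a\ZZ_p$, the composite
\begin{equation*}
\EOp_m\rightarrow\COp\rightarrow\GOp_2\xrightarrow{(v,1)}\EOp_2\rightarrow\EOp_n
\end{equation*}
has degree $v$.

We turn to the necessary conditions.
A morphism $\GOp_n\rightarrow\EOp_n$ of type $(v,w)$, precomposed with $\EOp_n\rightarrow\COp\rightarrow\GOp_n$, gives an endomorphism of type $(v,0)$.
So does a morphism $\EOp_m\rightarrow\EOp_n$ of degree $v$, precomposed with $\EOp_n\rightarrow\EOp_m$.
In both cases $p$ divides $v$ by Lemma~\ref{Duality:BorsukUlam}.
This proves the conditions in~(1) and~(4).
The condition in~(2) follows from that in~(1) by Proposition~\ref{Duality:Exchange}.
For~(3), we apply Lemma~\ref{Duality:BorsukUlam} to the given endomorphism and to its dual.
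We find that $p$ divides $v$ if and only if $p$ divides $w$.
\end{proof}

\section{Lifting morphisms to the sphere spectrum}\label{Sphere}

We show that a morphism of chain operads with values in $\EOp_n$ lifts to spectra after a further rescaling.
The size of this rescaling depends only on the dimension of the cells of the source operad.

\subsubsection{Cellular operads}\label{Sphere:Cells}
Let $\WOp$ be a topological operad with $\WOp(0)=\emptyset$ and with $\WOp(1)$ a point.
Let $\WOp_r\subset\WOp$ be the suboperad generated by the operations of arity at most $r$, and put $\partial\WOp(r)=\WOp_{r-1}(r)$.
We say that $\WOp$ is \emph{cellular of slope} $D$ if the following conditions hold for all $r\geq 2$:
\begin{enumerate}
\item the pair $(\WOp(r),\partial\WOp(r))$ is a finite CW pair of dimension at most $D(r-1)-1$;
\item the operad $\WOp_r$ is the pushout of $\WOp_{r-1}$ along the map of free operads induced by the inclusion $\partial\WOp(r)\subset\WOp(r)$.
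\end{enumerate}
These pushouts are homotopy pushouts, even when $\Sigma_r$ does not act freely.
Indeed, in the absence of operations of arity zero, a tree has no non-trivial automorphism fixing its leaves.
To extend a morphism from $\WOp_{r-1}$ to $\WOp_r$ thus amounts to extending a Borel $\Sigma_r$-equivariant map from $\partial\WOp(r)$ to $\WOp(r)$.
(See~\cite{GopplWeiss} for this filtration of mapping spaces by the arity.)

We use two standard examples.
The Boardman--Vogt resolution~\cite{BoardmanVogt} of $\DOp_\infty$ is made of cubes whose coordinates are the lengths of the inner edges of a tree.
A tree with $r$ leaves has at most $r-2$ inner edges, so this resolution is cellular of slope $1$.
The operad $\DOp_m$ is cellular of slope $m$, with $\partial\DOp_m(r)$ the boundary of the manifold $\DOp_m(r)$ (see~\cite{SalvatoreLabels}).

\subsubsection{A filtration of the sphere}\label{Sphere:Filtration}
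Let $H=H\FF_p$. For $w\geq 0$, we form the totalization
\begin{equation*}
F^w=\Tot\bigl(\tau_{\geq w}(H^{\wedge(\bullet+1)})\bigr).
\end{equation*}
The Whitehead tower is a lax symmetric monoidal functor. Hence the spectra $F^w$ form a filtered $E_\infty$-ring with $F^0=\Sph_p$.
This construction appears in~\cite{GIKR}, with $MU$ in place of $H$.

\begin{lemm}\label{Sphere:Connectivity}
The spectrum $F^w$ is connective, and the map $F^w\rightarrow\Sph_p$ identifies $\pi_0F^w$ with $p^w\ZZ_p$.
Moreover $\pi_iF^w=0$ for $0<i<2w/3-1$.
\end{lemm}

\begin{proof}
The $E_2$-page of the Bousfield--Kan spectral sequence of $F^w$ is the part $t\geq w$
of the Adams $E_2$-page $\Ext^{s,t}(\FF_p,\FF_p)$.
These groups are finite, so the spectral sequence converges completely. They vanish for $t<s$, so $F^w$ is connective.

In the stem $t-s=0$ we have one copy of $\FF_p$ for each $s\geq w$.
None of these classes is a boundary, since their images in the Adams spectral sequence detect the powers $p^s$.
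This gives the assertion on $\pi_0$.

At every prime, $\Ext^{s,t}(\FF_p,\FF_p)=0$ for $0<t-s<2s-3$ (see~\cite[Theorem 3.4.5]{Ravenel}).
A non-zero class in a stem $i>0$ therefore satisfies $s\leq(i+3)/2$ and $i+s\geq w$.
These inequalities give $i\geq 2w/3-1$.
\end{proof}

\subsubsection{Operads with graded coefficients}\label{Sphere:Coefficients}
Let $R=\{R_k\}_{k\geq 0}$ be a graded $E_\infty$-ring.
We place the spectrum $\Sigma^\infty_+\DOp_n(r)$ in weight $1-r$, which gives an operad in $\ZZ$-graded spectra.
We then apply the lax symmetric monoidal functor which takes $X$ to the part of weight zero of $X\wedge R$.
We obtain an operad in spectra $\DOp_n\langle R\rangle$, natural in $R$, such that
\begin{equation*}
\DOp_n\langle R\rangle(r)=\DOp_n(r)_+\wedge R_{r-1}.
\end{equation*}
If $R_k=B$ for all $k$, with the products of a fixed $E_\infty$-ring $B$, then this operad is $B\wedge(\DOp_n)_+$.

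We apply this construction to $R_k=F^{bk}$, for a positive integer $b$.
The maps $F^{bk}\rightarrow\Sph_p$ give a morphism
\begin{equation*}
\iota:\DOp_n\langle R\rangle\rightarrow\SOp_n.
\end{equation*}
By Lemma~\ref{Sphere:Connectivity}, the ring $R$ is connective, and division by $p^{bk}$ in weight $k$
identifies the graded ring $\pi_0R$ with the constant graded ring $\ZZ_p$.
The truncation $R\rightarrow H\pi_0R$ therefore gives a second morphism
\begin{equation*}
\rho:\DOp_n\langle R\rangle\rightarrow H\ZZ_p\wedge(\DOp_n)_+.
\end{equation*}
In arity $r$, the composite of $\iota$ with the Hurewicz map is $p^{b(r-1)}\rho$.

\begin{prop}\label{Sphere:Lifting}
Let $\WOp$ be cellular of slope $D$, let $n$ be finite, and let $b\geq 3D/2$ be an integer.
For every morphism $f:C_*(\WOp;\ZZ_p)\rightarrow\EOp_n$, there is a morphism $\Sph_p\wedge\WOp_+\rightarrow\SOp_n$
which induces $p^{b(r-1)}H_*(f)$ in homology in each arity $r$.
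\end{prop}

\begin{proof}
The morphism $f$ gives a morphism of operads in spectra $\Sigma^\infty_+\WOp\rightarrow H\ZZ_p\wedge(\DOp_n)_+$.
It is enough to lift this morphism along $\rho$. We can then compose with $\iota$ and extend scalars to $\Sph_p$.

We construct the lift on $\WOp_r$ by induction on $r$. There is nothing to do for $r=1$.
Let $r\geq 2$, and let $X$ be the cofiber of $\Sigma^\infty_+\partial\WOp(r)\rightarrow\Sigma^\infty_+\WOp(r)$.
The fiber of $\rho$ in arity $r$ is $\DOp_n(r)_+\wedge\tau_{\geq 1}R_{r-1}$.
Since $X$ is finite, the obstruction to extending a lift from $\WOp_{r-1}$ to $\WOp_r$ lies in
\begin{equation}\label{ObstructionGroup}
\pi_{-1}\bigl((\DOp_n(r)_+\wedge Y)^{h\Sigma_r}\bigr),\qquad\text{where}\quad Y=\map(X,\tau_{\geq 1}R_{r-1}).
\end{equation}
The spectrum $X$ has dimension at most $D(r-1)-1$.
By Lemma~\ref{Sphere:Connectivity}, the homotopy of $\tau_{\geq 1}R_{r-1}$ vanishes below degree $2b(r-1)/3-1\geq D(r-1)-1$.
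Hence $Y$ is connective.

The space $\DOp_n(r)$ is equivalent to a finite free $\Sigma_r$-complex.
A free cell of dimension $c$ contributes the spectrum $((\Sigma_r)_+\wedge\Sigma^cY)^{h\Sigma_r}\simeq\Sigma^cY$ to the homotopy fixed points.
The spectrum in~\eqref{ObstructionGroup} is therefore connective, and the obstruction vanishes.
The compatible lifts so obtained define a lift on $\WOp$, which is the colimit of the operads $\WOp_r$.
\end{proof}

\begin{proof}[Proof of Theorem~B]
Let $v\in p^{a+2}\ZZ_p$.
By Theorem~A, there is a morphism $\COp\rightarrow\EOp_n$ of degree $v/p^2$.
We apply Proposition~\ref{Sphere:Lifting} to the Boardman--Vogt resolution of $\DOp_\infty$, with $D=1$ and $b=2$.
We get a morphism $\SOp_\infty\rightarrow\SOp_n$ of degree $v$, and we precompose it with $\SOp_m\rightarrow\SOp_\infty$.

Conversely, take a morphism $\SOp_m\rightarrow\SOp_n$ of degree $v$.
We precompose it with $\SOp_n\rightarrow\SOp_m$ and we extend scalars to $H\ZZ_p$.
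The result is an endomorphism of type $(v,0)$, so $p$ divides $v$ by Lemma~\ref{Duality:BorsukUlam}.
This proves~(1).

For~(2), we put $b=\lceil 3n/2\rceil$.
Theorem~A gives an endomorphism of $\EOp_n$ of type $(v/p^b,w/p^b)$.
We apply Proposition~\ref{Sphere:Lifting} to this endomorphism, with $\WOp=\DOp_n$.
\end{proof}

\section{Consequences for algebras}\label{Applications}

Our morphisms act on categories of algebras by restriction of structure. We record two instances.

The Hochschild cochain complex of an associative algebra carries an action of a model of $\EOp_2$ over any ground ring.
This action induces the cup product and the Gerstenhaber bracket in cohomology (see~\cite{McClureSmith,BergerFresse}).
The morphism of Theorem~\ref{Gauges:Formality} is represented by a strict morphism from a cofibrant resolution of $\GOp_2$ to this model.
We obtain a $p$-adic version of the homotopy Gerstenhaber structure which Tamarkin's theorem provides in characteristic zero:

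\begin{cor}
The Hochschild cochain complex of any associative $\ZZ_p$-algebra is an algebra over a cofibrant resolution of the Gerstenhaber operad.
In cohomology, its bracket is the Gerstenhaber bracket and its product is $p^a$ times the cup product.\qed
\end{cor}

Restriction along the morphism $\SOp_\infty\rightarrow\SOp_2$ of Theorem~B gives:

\begin{cor}
There is a functor from non-unital $E_2$-algebras in $\Sph_p$-modules to non-unital $E_\infty$-algebras in $\Sph_p$-modules
which preserves the underlying module.
On homotopy groups, it replaces the product $xy$ by $p^3xy$ for $p$ odd, and by $32xy$ for $p=2$.\qed
\end{cor}

\subsubsection{Remark: the cases which remain}
By Theorem~B, the least valuation of the degree of a morphism $\SOp_\infty\rightarrow\SOp_2$
lies between $1$ and $3$ for $p$ odd, and between $1$ and $5$ for $p=2$.
For chain operads at $p=2$, the corresponding valuation lies between $1$ and $3$.
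The methods of this article do not determine these numbers.

\end{document}
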